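\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Wrinkled plates and $C^{1,\alpha}$ isometric embeddings in Whitney's dimension for every $\alpha<1$}
\author{Claude}
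\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, by iterated wrinkling, that every closed $n$-dimensional Riemannian manifold has an isometric embedding into $\R^{2n}$ of class $C^{1,\alpha}$, for any $\alpha<1$. Such embeddings approximate every short embedding uniformly. For a metric of class $C^\beta$, $\beta\le2$, the same holds for any $\alpha<\beta/2$. The main step is to solve the F\"oppl--von K\'arm\'an stretching constraint for an $n$-dimensional plate with $n$ normal directions. The wrinkles are placed on Cantor families of hyperplanes, in such a way that the term which couples bending and stretching vanishes.
\end{abstract}

\section{Introduction}

A thin sheet can store extra length in small wrinkles. In the F\"oppl--von K\'arm\'an theory (see \cite{FJM}) the stretching of a plate with in-plane displacement $u$ and out-of-plane displacement $v$ is $\sym\nabla u+\frac12\nabla v\otimes\nabla v$. Vel\v{c}i\'c \cite{V} derived the corresponding model for a plate with periodic wrinkles of shape $\theta_0$. Its stretching contains the additional term $-\theta_0\nabla^2v$, so that wrinkles on a bent plate are in general stretched. The same term is the leading error when isometric embeddings are built by adding finer and finer wrinkles, and it limits their regularity. Here we show that $n$ normal directions suffice to remove it from an $n$-dimensional plate.

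By the theorem of Nash and Kuiper \cite{N,K}, every short embedding of positive codimension is a uniform limit of $C^1$ isometric embeddings. With Whitney's theorem \cite{W}, this puts every closed Riemannian $n$-manifold isometrically into $\R^{2n}$. K\"all\'en \cite{Ka} obtained the regularity $C^{1,\alpha}$ for every $\alpha<1$, but in a space whose dimension is of order $n^2$. In codimension one such regularity is out of reach, since positively curved spheres in $\R^3$ are rigid for $\alpha>2/3$ (Borisov, see \cite{CDS}). For flexibility in codimension one see \cite{CDS,CS1,CHI,I}.

The regularity which can be reached in Whitney's dimension was studied by Cao and Sz\'ekelyhidi \cite{CS2}. They obtained embeddings into $\R^{2n}$ with $\alpha<1/(n+2)$; see \cite{Z,LL} for later local results. For $n=2$, Lewicka \cite{L} reached every $\alpha<1$ for immersions of planar domains into $\R^4$, and smooth isometric immersions of closed surfaces into $\R^4$ are constructed in the preprint \cite{O}. For general $n$, Cao, Hirsch, Inauen and Lewicka \cite{CHIL} reached every $\alpha<1$ in codimension $\frac{n(n-1)}2+1$ for the F\"oppl--von K\'arm\'an constraint, which is also called the Monge--Amp\`ere system. Inauen and Lewicka \cite{IL} showed how to pass from this system to isometric immersions.

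We prove that codimension $n$ suffices for every $\alpha<1$ and every $n$. This holds for isometric immersions and embeddings of closed manifolds (Theorem \ref{main}) and for the F\"oppl--von K\'arm\'an constraint (Corollary \ref{vk}). Thus K\"all\'en's regularity is attained in Whitney's dimension. In general neither the dimension $2n$ nor the range $\alpha<1$ can be improved (Remark \ref{sharp}).

A general metric defect needs wrinkles in $n(n+1)/2$ directions, and only $n$ normal directions are available. We concentrate all wrinkles, at many scales, near hyperplanes in general position. At most $n$ of these meet at a point. At each scale we also correct the plate so that it is curved in at most $p$ normal directions where $p$ hyperplanes meet. A face of dimension $d$ inside a new hyperplane then has $d+1$ normal directions left free, which is just enough for a nonvanishing field of free normals to exist along that hyperplane. New wrinkles point along these fields, and they interact neither with the plate nor with each other. To keep the regularity, we choose the amplitudes and normals for many scales first, and only then add all these wrinkles at one common frequency.

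Several tools are borrowed. Errors are absorbed into amplitudes as in \cite{Ka}, and oscillating errors are integrated by parts as in \cite{CHI}. Mollification is used as in \cite{CDS}. Lemma \ref{para} is a form of Bony's decomposition \cite{B}. The use of thin supports to separate directions is inspired by the Mikado flows of \cite{DS}. We also use Lebesgue's brick tiling and the shifted covers of Kolmogorov and Ostrand \cite{Os}.

Throughout, $n\ge2$ and $k\ge n$. We write $a\odot b=\sym(a\otimes b)$, and $\Pi_W$ for the orthogonal projection onto a subspace $W$. The supremum norm is $\|\cdot\|_0$ and the H\"older seminorm on a set $U$ is $[\cdot]_{a;U}$; we omit $U$ if it is the whole space. The norm of $C^s$ is $\|\cdot\|_s$, where $C^{1+a}=C^{1,a}$ for $0<a<1$. Mollifiers are smooth, even, nonnegative and supported in the unit ball. The metric induced by a map $y$ is $y^*e=\nabla y^T\nabla y$, and $y$ is short for $g$ if $y^*e\le g$.

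\section{Setting up the problem}

Let $v,w\in C^1(\R^n;\R^k)$ and $u\in C^0(\R^n;\R^n)$. We think of $v$ as a plate and of $w$ as wrinkles added to it. Define the distributions
\[
\cB_v(w)=\sym(\nabla v^T\nabla w)-\sym\nabla(\nabla v^Tw),\qquad
\cS_v(w,u)=\nabla w^T\nabla w+2\cB_v(w)+2\sym\nabla u .
\]
For $v\in C^2$ we have $\cB_v(w)=-w\cdot\nabla^2v$, which is the coupling term of \cite{V}. The tensor $\cS_v(w,u)$ is twice the change of stretching caused by the displacements $w$ and $u-\nabla v^Tw$. Our first goal is to solve $\cS_v(w,u)=D$ for a given positive definite field $D$.

The definitions give
\begin{equation}\label{comp}
\cS_v(w+w',u+u'-\nabla w^Tw')=\cS_v(w,u)+\cS_{v+w}(w',u').
\end{equation}
They also give, for any open set $U$ and subspace $W\subset\R^k$,
\begin{equation}\label{free}
w(U)\subset W\ \text{ and }\ \Pi_Wv\text{ affine on }U\quad\Longrightarrow\quad\cB_v(w)=0\text{ on }U .
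\end{equation}

Let $N=n(n+1)/2$ and let $\xi_1,\dots,\xi_N\in\Z^n$ be the vectors $e_a$ and $e_a+e_b$, $a<b$. Every symmetric matrix is uniquely written as $D=\sum_j\lambda_j(D)\,\xi_j\otimes\xi_j$. We put $D_*=\sum_j\xi_j\otimes\xi_j$.

Fix $\theta\in(\frac12,1)$. The construction has two large integer parameters, $L$ and $M\ge2N$. We put
\[
r_m=L^{-m},\qquad K=L^{M+1},
\]
and let $j(m)\in\{1,\dots,N\}$ be congruent to $m$ modulo $N$. Up to the end of Section \ref{sstage} we use the following conventions.
\begin{itemize}
\item The constants $C,c$ depend only on $n,k,\theta$, and $L$ is large in terms of them.
\item $X\lesssim Y$ means $X\le C_LC^MY$, where $C_L$ may depend on $L$ but not on $M$.
\item $F\simeq G$ means $F-G=\sym\nabla u$ for a continuous $u$ with $\|u\|_0$ bounded in terms of $n,k,\theta,L,M$.
\end{itemize}
For any $\eta>0$ we have $C_LC^M\le K^\eta$ if we choose first $L$ and then $M$ large enough.

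We use the usual estimates for the mollification $f_t$ of $f$ at scale $t$. Among them are $\|f-f_t\|_0\le Ct^{1+a}[\nabla f]_a$ and the commutator estimate of \cite{CDS},
\begin{equation}\label{comm}
\|\nabla^i((fh)_t-f_th_t)\|_0\le C_it^{2a-i}[f]_a[h]_a,\qquad 0<a\le1,\quad i\ge0 .
\end{equation}

\section{Multiscale wrinkles}

\subsection{Two estimates}

\begin{lemma}\label{sum}
Let $b\ge2$ and $s_m=b^{-m}$. If
\[
\|P_m\|_0\le s_m^{2\theta},\qquad\|\nabla P_m\|_0\le s_m^{2\theta-1},\qquad[\nabla P_m]_\theta\le s_m^{\theta-1}
\]
for $m\ge0$, then $\|\sum_mP_m\|_{2\theta}\le C$.
\end{lemma}
\begin{proof}
The series converges in $C^1$. Between two points at distance $t$ its gradient changes by at most
$\sum_{s_m<t}2s_m^{2\theta-1}+\sum_{s_m\ge t}s_m^{\theta-1}t^\theta\le Ct^{2\theta-1}$.
\end{proof}

\begin{lemma}\label{para}
Let $a,b$ be scalar functions of class $C^{1,\theta}$ on $B=B(x_0,2)$, with $\supp a\subset B(x_0,1)$ and $\nabla b(x_0)=0$. Then $\nabla a\odot\nabla b=\sym\nabla u+F$, where $u,F$ are continuous, supported in $B$, and
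\[
\|u\|_0+\|F\|_{2\theta}\le C\|a\|_{1+\theta}[\nabla b]_{\theta;B}.
\]
\end{lemma}
\begin{proof}
Let $a_l,b_l$, $l\ge2$, be the mollifications at scale $2^{-l}$. Telescoping $\nabla a_l\odot\nabla b_l$ gives the identity with
\begin{align*}
u&=\sum_{l\ge2}\big((a_{l+1}-a_l)\nabla b_{l+1}+(b_{l+1}-b_l)\nabla a_l\big),\\
F&=\nabla a_2\odot\nabla b_2-\sum_{l\ge2}\big((a_{l+1}-a_l)\nabla^2b_{l+1}+(b_{l+1}-b_l)\nabla^2a_l\big).
\end{align*}
Normalize $\|a\|_{1+\theta}=[\nabla b]_{\theta;B}=1$. The $l$-th term of $u$ is bounded by $C2^{-l(1+\theta)}$. The $i$-th derivatives of the $l$-th term of $F$ are bounded by $C2^{l(i-2\theta)}$, $i=0,1,2$. Now apply Lemma \ref{sum}.
\end{proof}

\subsection{Hyperplanes in general position}

A pair $(\xi,t)\in\Z^n\times\R$ defines the family of hyperplanes $\{\xi\cdot x\in t+\Z\}$. We use the following finitely many families.
\begin{enumerate}
\item For each $j\le N$, the \emph{permanent} family $(\xi_j,t_j)$ and the \emph{initial} family $(\xi_j,t_j')$.
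\item For each $i\le k$, the families $(e_a,t_{i,a})$, $a\le n$. They are the walls of a grid of unit cubes, called \emph{grid $i$}.
\item For each $j\le N$, the \emph{brick walls of type $j$}. These are the families $(e_a,t_{j,a,\pi})$, where $a\le n$ and $\pi\in(\Z/2)^{a-1}$.
\end{enumerate}
We fix the offsets so that, together with $1$, they are linearly independent over $\mathbb Q$. Then hyperplanes through a common point have linearly independent normals, because an integer relation between the normals would give one between the offsets modulo $\Z$.

The hyperplanes divide $\R^n$ periodically into relatively open bounded convex polytopes, called \emph{faces}. Those of dimension $n$ are \emph{chambers}. By the above,
\begin{equation}\label{codim}
\text{a face }\sigma\text{ lies in exactly }n-\dim\sigma\text{ hyperplanes.}
\end{equation}
We write $\sigma\le\tau$ if $\sigma\subset\bar\tau$. The set $\st\sigma=\bigcup_{\tau\ge\sigma}\tau$ is open. A closed union of faces which meets $\st\sigma$ contains $\sigma$.

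The \emph{bricks of type $j$} are the closed cubes
\[
\big\{x:\ z_a\le x_a-t_{j,a,(z_1,\dots,z_{a-1})\bmod2}\le z_a+1,\ \ a=1,\dots,n\big\},\qquad z\in\Z^n .
\]
They tile $\R^n$ and are unions of faces. For every $x$,
\begin{equation}\label{brick}
\#\{\text{bricks of type $j$ containing }x\}\le1+\#\{\text{brick walls of type $j$ through }x\}.
\end{equation}
To see this, choose $z_1,z_2,\dots$ successively. The admissible choices form a tree whose leaves are the bricks containing $x$. A node has at most two children, and it has two only if $x$ lies in the corresponding wall. Two nodes of the same depth differ by $1$ in the first entry in which they differ, so they correspond to different families.

\begin{lemma}\label{pou}
There are $\rho>0$ and two smooth partitions of unity $(\psi_\sigma)$ and $(\psi'_\sigma)$, indexed by the faces and compatible with integer translations, with the following properties.
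\begin{enumerate}
\item[(i)] The supports of $\psi_\sigma$ and $\psi'_\sigma$ lie in $\st\sigma$. If either comes within distance $10\rho$ of a closed union of faces $Y$, then $\sigma\subset Y$.
\item[(ii)] If $\dist(\supp\psi_\sigma,\supp\psi'_\tau)\le10\rho$, then $\sigma\le\tau$.
\item[(iii)] For each $x$, the faces with $\psi_\sigma(x)\ne0$ form a chain for $\le$.
\item[(iv)] $\dist(t_j-t_j',\Z)\ge4\rho$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\psi_\sigma$ with compact support in the open star of the barycenter of $\sigma$ in the barycentric subdivision. This gives (iii), and that star lies in $\st\sigma$. By periodicity there is $\rho_1>0$ such that $\dist(\supp\psi_\sigma,\R^n\setminus\st\sigma)>2\rho_1$ for all $\sigma$. The open sets $\st\tau\cap\{\dist(\cdot,\tau)<\rho_1\}$ cover $\R^n$, and we take $\psi'_\tau$ with compact support in them. If $10\rho<\rho_1$, the assumption of (ii) implies that $\tau$ meets $\st\sigma$, so $\sigma\le\tau$. Properties (i) and (iv) hold for small $\rho$.
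\end{proof}

The following lemma is the only place where $k\ge n$ is needed.

\begin{lemma}\label{normal}
Let $H$ be one of the hyperplanes. Suppose that for each face $\sigma\subset H$ a subspace $V_\sigma\subset\R^k$ is given, with $\dim V_\sigma\le n-1-\dim\sigma$. Then there are unit vectors $\zeta_\sigma\perp V_\sigma$ such that
\[
\Big|\sum_{\sigma\subset H}\psi_\sigma(x)\zeta_\sigma\Big|\ge c_0\qquad\text{whenever }\dist(x,H)\le10\rho .
\]
The constant $c_0>0$ does not depend on the subspaces.
\end{lemma}
\begin{proof}
We choose $\zeta_\sigma$ by induction on $\dim\sigma$. A chain of proper faces of $\sigma$ has at most $\dim\sigma$ elements, whereas $\dim V_\sigma^\perp\ge\dim\sigma+1$. For each such chain there is therefore a unit vector $\zeta\in V_\sigma^\perp$ orthogonal to the vectors already chosen for that chain. The number of chains is bounded. The relative measure of $\{|\zeta\cdot(\cdot)|<c\}$ in the unit sphere of $V_\sigma^\perp$ tends to zero with $c$. Hence we can choose $\zeta_\sigma$ in that sphere with $|\zeta_\sigma\cdot\zeta|\ge c$ for all these $\zeta$.

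Along any chain, each vector is now at distance at least $c$ from the span of the preceding ones. Their Gram determinant is thus bounded below, and so are the norms of their convex combinations. We conclude by Lemma \ref{pou}(i),(iii).
\end{proof}

By the objects \emph{of level $m$} we mean the images of these hyperplanes, faces, cubes, bricks and partitions of unity under $x\mapsto r_mx$.

\subsection{Profiles and amplitudes}

Define the closed subsets of $\R$
\[
J_{j,m}=\{t:\dist(L^mt-t_j,\Z)\le\rho\},\quad
J'_{j,m}=\{t:\dist(L^mt-t'_j,\Z)\le\rho\},\quad
\cC_j=\bigcap_{m\ge1}J_{j,m}.
\]
Each component of $J_{j,m}$ corresponds to one permanent hyperplane of level $m$. By Lemma \ref{pou}(iv),
\begin{equation}\label{sep}
\dist(J_{j,m},J'_{j,m})\ge2\rho r_m .
\end{equation}

\begin{lemma}\label{profile}
Let $1\le m\le M$ and $j=j(m)$. There are $r_m$-periodic functions $\Gamma_m\in C^{1,\theta}(\R)$ and $\Phi_m\in C^2(\R)$ such that
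\begin{enumerate}
\item[(i)] $\supp\Gamma_m\subset J'_{j,m}\cap\bigcap_{m<l\le M}J_{j,l}$, and $\Gamma_m$ is locally affine outside $\bigcap_{l>M}J_{j,l}$;
\item[(ii)] $\|\Gamma_m\|_0\lesssim r_M$, $\ \|\Gamma_m'\|_0\lesssim1$, $\ [\Gamma_m']_\theta\lesssim r_M^{-\theta}$;
\item[(iii)] $\Phi_m''=(\Gamma_m')^2-1$, $\ \|\Phi_m\|_0\le Cr_m^2$, $\ \|\Phi_m'\|_0\le Cr_m$, $\ [\Phi_m']_\theta\le Cr_m^{1-\theta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $b=\lfloor\rho L\rfloor$. For large $L$ we have $b\ge6$ and $L/b\le2/\rho\le L^{1-\theta}$. Each component of $J_{j,l}$ or $J'_{j,l}$ contains at least $b$ components of $J_{j,l+1}$. We call the first $b$ of them its children.

Give mass $r_p$ to an interval of level $p$, and divide the mass equally among children, repeatedly. An interval of length $t\in[r_{l+1},r_l]$, $l\ge p$, meets at most $3t/r_{l+1}$ intervals of level $l+1$. Their total mass is at most
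\begin{equation}\label{mass}
3t(L/b)^{l+1-p}\le Ct(r_p/t)^{1-\theta}=Cr_p^{1-\theta}t^\theta .
\end{equation}

Consider the descendants $I$ of level $M$ of the components of $J'_{j,m}$. There are $b^{M-m}$ of them per period. For each $I$, let $\mu$ be the probability measure obtained by dividing mass indefinitely, starting from the first child of $I$. Put $a=\lfloor b/3\rfloor r_{M+1}$, and let $h_I$ be the compactly supported function with
\[
h_I''=\mu-2\mu(\cdot-a)+\mu(\cdot-2a).
\]
It is supported in $I$, and $h_I''$ is supported in $\bigcap_{l>M}J_{j,l}$. We have $|h_I'|\le1$ and, by \eqref{mass}, $[h_I']_\theta\le Cr_{M+1}^{-\theta}$. The integral $\int(h_I')^2$ does not depend on $I$ and is at least $a-r_{M+1}\ge cr_M$.

Set $\Gamma_m=s\sum_Ih_I$, where $s>0$ is chosen so that $(\Gamma_m')^2$ has mean $1$. Then $s^2\le C(L/b)^{M-m}$, and (i) and (ii) follow. The integral of $(\Gamma_m')^2$ over an interval of length $t\le r_m$ is at most $Cr_m^{1-\theta}t^\theta$. This follows from \eqref{mass} if $t\ge r_M$, and from the bound for $s^2$ if $t\le r_M$. Hence (iii) holds for the periodic second primitive of $(\Gamma_m')^2-1$ with mean zero.
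\end{proof}

From now on $\Gamma_m$ and $\Phi_m$ also denote the functions $\Gamma_m(\xi_{j(m)}\cdot x)$ and $\Phi_m(\xi_{j(m)}\cdot x)$ on $\R^n$. We write $\Sigma_m\subset\R^n$ for the support of the first of them.

Let $Y:\R^n\to\R^k$ and $f:\R^n\to\R$ be smooth, with $|Y|^2=f$ near $\Sigma_m$. With $\xi=\xi_{j(m)}$, and omitting the index $m$, we have
\[
\nabla(\Gamma Y)^T\nabla(\Gamma Y)=(\Gamma')^2f\,\xi\otimes\xi+\Gamma\Gamma'\,\xi\odot\nabla f+\Gamma^2\nabla Y^T\nabla Y.
\]
Since $(\Gamma')^2=1+\Phi''$, this is equal to
\begin{equation}\label{wave}
f\,\xi\otimes\xi+\Phi\nabla^2f+\Gamma^2\big(\nabla Y^T\nabla Y-\tfrac12\nabla^2f\big)
+\sym\nabla\big(\Phi'f\xi-\Phi\nabla f+\tfrac12\Gamma^2\nabla f\big).
\end{equation}
The third term will be small. The next lemma takes care of the first two.

\begin{lemma}\label{amp}
There is $\eps_1>0$, depending on $L$ but not on $M$, with the following property. Let $D$ be a symmetric matrix field with $\frac15\le\lambda_j(D)\le5$ for all $j$ and $\|\nabla D\|_{2\theta-1}\le\eps_1$. Then there are smooth functions $f_1,\dots,f_M$ such that
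\[
f_m\ge\tfrac12r_m^{2\theta},\qquad\|\nabla^if_m\|_0\lesssim r_m^{2\theta-i}\quad(0\le i\le4),
\]
and
\[
\sum_{m=1}^M\big(f_m\,\xi_{j(m)}\otimes\xi_{j(m)}+\Phi_m\nabla^2f_m\big)=D+E,\qquad\|E(\cdot/K)\|_{2\theta}\lesssim K^{-2\theta}.
\]
\end{lemma}
\begin{proof}
Let $S_m$ be mollification at scale $r_{m-1}$ for $m\ge1$, and $S_m=0$ for $m\le0$. For a symmetric matrix field $R\in C^{2\theta}$ put
\[
R_m=\lambda_{j(m)}(S_mR-S_{m-N}R),\qquad\cT R=\sum_{m=1}^M\Phi_m\nabla^2R_m .
\]
For $i=2,3$ we have
\[
\|\nabla^iR_m\|_0\le Cr_{m-1}^{2\theta-i}[\nabla R]_{2\theta-1}\le CL^{2\theta-2}r_m^{2\theta-i}[\nabla R]_{2\theta-1}.
\]
Lemma \ref{profile}(iii) and Lemma \ref{sum} give
\[
\|\cT R\|_{2\theta}\le CL^{2\theta-2}[\nabla R]_{2\theta-1}\le\tfrac12[\nabla R]_{2\theta-1}.
\]
So the equation $R+\cT R=D$ has a solution in $C^{2\theta}$. It satisfies $[\nabla R]_{2\theta-1}\le2\eps_1$ and $\|R-D\|_{2\theta}\le\eps_1$.

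Put $f_m=R_m+c_m$, with $c_m=r_m^{2\theta}$ for $m>N$, and with $c_1,\dots,c_N$ determined by $\sum_{j(m)=j}c_m=0$ for each $j$. For $m>N$ we have $\|R_m\|_0\le C_L\eps_1r_m^{2\theta}$. For $m\le N$ we have $f_m\ge\frac15-C\eps_1-C/L$. This gives the lower bounds when $\eps_1$ is small. The upper bounds are mollification estimates.

By telescoping, the identity holds with $E=\sum_j\lambda_j(S_{m_j}R-R)\,\xi_j\otimes\xi_j$, where $m_j>M-N$ is the last index with $j(m_j)=j$. Finally $\|E\|_0\lesssim K^{-2\theta}$, $\|\nabla E\|_0\lesssim K^{1-2\theta}$ and $[\nabla E]_{2\theta-1}\lesssim1$.
\end{proof}

\section{The wrinkled plate}

\subsection{Free normal directions}

The wrinkles already present in the plate are large compared with those we are about to add. What we need to remember about them is that, locally, they are functions of one variable which bend only on the sets $\cC_j$.

\begin{definition}\label{creased}
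A map $v\in C^1(\R^n;\R^k)$ is \emph{$\eps$-creased} if there is a finite, possibly empty, family of \emph{creases} $\iota$ as follows. Each crease consists of an index $j_\iota$, a closed set $Z_\iota\subset\cC_{j_\iota}$, a function $\gamma_\iota\in C^1(\R)$ which is locally affine outside $Z_\iota$ and has $[\gamma_\iota']_\theta\le1$, and a map $A_\iota:\R^n\to\R^k$ with $|A_\iota|\le K$. With $G_\iota(x)=\gamma_\iota(\xi_{j_\iota}\cdot x)$, we require that
\begin{enumerate}
\item[(i)] $\dist(Z_\iota,Z_{\iota'})\ge6$ if $\iota\ne\iota'$ and $j_\iota=j_{\iota'}$;
\item[(ii)] $|A_\iota(x)-A_\iota(x_0)|\le\eps$ if $|x-x_0|\le2$;
\item[(iii)] $\big[\nabla\big(v-\sum_\iota A_\iota(x_0)G_\iota\big)\big]_{\theta;B(x_0,2)}\le\eps$ for every $x_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{flat}
Let $v$ be $\eps$-creased, $\eps\le1$. There are $w^0\in C^{1,\theta}(\R^n;\R^k)$ and smooth maps $\nu_1,\dots,\nu_M:\R^n\to\R^k$ such that the following hold.
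\begin{enumerate}
\item[(a)] $\|w^0\|_{1+\theta}\lesssim\eps$, and $\cS_v(w^0,0)\simeq F$ for some $F$ with $\|F\|_{2\theta}\lesssim\eps^2$.
\item[(b)] $|\nu_m|\le1$ everywhere, $|\nu_m|\ge c_0/2$ near $\Sigma_m$, and $\|\nabla^i\nu_m\|_0\lesssim r_m^{-1}r_M^{1-i}$ for $i=1,2,3$.
\item[(c)] Let $x\in\Sigma_m$ and $U=B(x,\rho r_M)$, and let $W$ be the span of $\nu_m(U)$. Then $\Pi_W(v+w^0)$ is affine on $U$, and $\Pi_W\nu_l=0$ on $U$ for all $l>m$.
\end{enumerate}
\end{proposition}
\begin{proof}
We go through the levels $m=1,\dots,M$, starting from $v^0=v$. At level $m$ we construct fields $\nu_l^m$ for $l\le m$, and a map $v^m=v^{m-1}+w_m$. At the end we put $\nu_l=\nu_l^M$ and $w^0=\sum_mw_m$. In Steps 1 to 3 all geometric objects are of level $m$.

\medskip\noindent\emph{Step 1. The occupied directions.}
For a brick $Q$ let $x_Q$ be its center, and let $\varphi_Q$ be the mollification of its characteristic function at scale $\rho r_m$. For $l<m$ put
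\begin{equation}\label{nerve}
\nu_l^m=\sum_{Q\text{ of type }j(l)}\varphi_Q\,\nu_l^{m-1}(x_Q).
\end{equation}

Fix $j$. Consider the sets $Z_\iota$ with $j_\iota=j$, and the sets $\supp\Gamma_l\subset\R$ with $l<m$ and $j(l)=j$. They all lie in $J_{j,m}$. By \eqref{sep}, Lemma \ref{profile}(i) and Definition \ref{creased}(i), their mutual distances are at least $2\rho r_{m-1}$. So a component of $J_{j,m}$ meets at most one of them. If it meets one, we say that $\iota$, respectively $l$, \emph{owns} the corresponding permanent hyperplane.

For a chamber $\omega$ let $z_i(\omega)$ be the center of the cube of grid $i$ which contains $\omega$. Let $A_{\iota,\omega}\in\R^k$ be the vector whose $i$-th component is that of $A_\iota(z_i(\omega))$. For a face $\sigma$ let $V_\sigma\subset\R^k$ be spanned by the following vectors:
\begin{enumerate}
\item $e_i$, if $\sigma$ lies in a wall of grid $i$;
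\item $A_{\iota,\omega}$ for all chambers $\omega\ge\sigma$, if $\sigma$ lies in a hyperplane owned by $\iota$;
\item $\nu_l^{m-1}(x_Q)$ for all bricks $Q\supset\sigma$ of type $j(l)$, if $\sigma$ lies in a hyperplane owned by $l$.
\end{enumerate}
Clearly $V_\sigma\supset V_\tau$ if $\sigma\le\tau$. Put $P_\sigma=\Pi_{V_\sigma^\perp}$.

If $\sigma$ lies in no wall of grid $i$, then $z_i(\omega)$ is the same for all $\omega\ge\sigma$. Hence, modulo the vectors of the first kind, the vectors of the second kind add at most one dimension for each owner $\iota$. By \eqref{brick}, an owner $l$ adds at most one dimension for its own hyperplane and one for each brick wall of type $j(l)$ containing $\sigma$. There is at most one owner for each $j$, so no hyperplane is counted twice. Thus $\dim V_\sigma$ is at most the number of hyperplanes containing $\sigma$ which are not initial.

By \eqref{codim}, Lemma \ref{normal} applies to every initial hyperplane with normal $\xi_{j(m)}$. We set
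\[
\nu_m^m=\sum_\sigma\psi_\sigma\zeta_\sigma,
\]
where the sum is over the faces lying in these hyperplanes.

\medskip\noindent\emph{Step 2. Affine approximations.}
A chamber $\omega$ lies between two consecutive permanent hyperplanes with normal $\xi_{j_\iota}$. They determine a component of $\R\setminus J_{j_\iota,m}$, on which $\gamma_\iota$ is affine. Let $G_{\iota,\omega}$ be the affine function on $\R^n$ which agrees with $G_\iota$ over that component. We claim that
\begin{equation}\label{branch}
G_\iota=G_{\iota,\omega}=G_{\iota,\omega'}\ \text{ on }\supp\psi'_\tau
\end{equation}
whenever $\omega,\omega'\ge\tau$ and $\tau$ lies in no hyperplane owned by $\iota$. Indeed, by Lemma \ref{pou}(i) the projection of $\supp\psi_\tau'$ under $x\mapsto\xi_{j_\iota}\cdot x$ lies either in one component of $\R\setminus J_{j_\iota,m}$, or in two adjacent components together with the interval between them. In the second case that interval misses $Z_\iota$. In both cases $\gamma_\iota$ is affine on the whole set, and $G_{\iota,\omega}=G_{\iota,\omega'}$ everywhere.

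Let $b_\omega$ be the map whose $i$-th component is the remainder of the first order Taylor expansion at $z_i(\omega)$ of the $i$-th component of $v^{m-1}-\sum_\iota A_{\iota,\omega}G_\iota$. Then
\begin{equation}\label{aff}
a_\omega=v^{m-1}-b_\omega-\sum_\iota A_{\iota,\omega}(G_\iota-G_{\iota,\omega})
\end{equation}
is affine. Let $\omega,\omega'\ge\tau$. Modulo the vectors of the first kind in $V_\tau$, we have $b_\omega=b_{\omega'}$ and $A_{\iota,\omega}=A_{\iota,\omega'}$, hence
\[
a_\omega-a_{\omega'}=\sum_\iota A_{\iota,\omega}(G_{\iota,\omega}-G_{\iota,\omega'}).
\]
Only owners of hyperplanes containing $\tau$ contribute to this sum, so it takes values in $V_\tau$. Therefore $\hat a_\tau=P_\tau a_\omega$ does not depend on $\omega\ge\tau$, and
\begin{equation}\label{compat}
P_\sigma\hat a_\tau=\hat a_\sigma\qquad\text{for }\sigma\le\tau .
\end{equation}

\medskip\noindent\emph{Step 3. The correction.}
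Put
\begin{equation}\label{wm}
w_m=\sum_\tau\psi'_\tau\,(\hat a_\tau-P_\tau v^{m-1})=-\sum_\tau\psi'_\tau P_\tau b_{\omega(\tau)},
\end{equation}
where $\omega(\tau)\ge\tau$ is any chamber. The second equality follows from \eqref{aff}, because each term of the last sum there is annihilated either by $P_\tau$ or, through \eqref{branch}, by $\psi'_\tau$.

Let $\beta_m$ be the supremum over $x_0$ of the seminorm in Definition \ref{creased}(iii), with $v^m$ in place of $v$. On a ball of radius $Cr_m\le1$ containing $\st\tau$ we have
\[
|b_{\omega(\tau)}|\le C\beta_{m-1}r_m^{1+\theta},\qquad|\nabla b_{\omega(\tau)}|\le C\beta_{m-1}r_m^\theta,\qquad[\nabla b_{\omega(\tau)}]_\theta\le C\beta_{m-1}.
\]
So each term of the last sum in \eqref{wm} has $C^{1,\theta}$ norm at most $C\beta_{m-1}$. The supports have bounded overlap. Hence $\|w_m\|_{1+\theta}\le C\beta_{m-1}$ and $\beta_m\le C\beta_{m-1}$. This gives $\beta_m\le C^m\eps$ and $\|w^0\|_{1+\theta}\lesssim\eps$.

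By Lemma \ref{pou}(ii), within distance $10\rho r_m$ of $\supp\psi_\sigma$ only faces $\tau\ge\sigma$ occur in \eqref{wm}. For these $P_\sigma P_\tau=P_\sigma$, and \eqref{compat} gives
\begin{equation}\label{isaff}
P_\sigma v^m=\hat a_\sigma\qquad\text{within distance $10\rho r_m$ of }\supp\psi_\sigma .
\end{equation}

\medskip\noindent\emph{Step 4. Proof of (b) and (c).}
From \eqref{nerve} we get $\|\nabla^i\nu_l^m\|_0\le Cr_m^{1-i}\|\nabla\nu_l^{m-1}\|_0$ for $i=1,2,3$. This gives the derivative bounds in (b). Moreover, for $l\le m$,
\begin{equation}\label{convex}
\nu_l(y)\text{ is a convex combination of values }\nu_l^m(y')\text{ with }|y'-y|\le Cr_{m+1}\le\rho r_m .
\end{equation}
In particular $|\nu_m|\le1$ and $|\nu_m-\nu_m^m|\le C/L$. The set $\Sigma_m$ lies within $\rho r_m$ of the initial hyperplanes used at level $m$, so (b) follows.

Let $x,U,W$ be as in (c). By \eqref{convex}, $W$ lies in the span of the vectors $\zeta_\sigma$ of level $m$ with $\dist(x,\supp\psi_\sigma)\le2\rho r_m$. By \eqref{isaff}, $\Pi_Wv^m$ is affine on $U$.

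Now let $l>m$, and let $\sigma$ be a face of level $l$ such that $\supp\psi_\sigma$ or $\supp\psi'_\sigma$ comes within $2\rho r_l$ of $x$. The point $x$ lies within $\rho r_l$ of a hyperplane of level $l$ owned by $m$. By \eqref{convex} and \eqref{nerve}, $W$ lies in the span of the vectors $\nu_m^{l-1}(x_Q)$, where $Q$ runs over the bricks of level $l$ and type $j(m)$ within $3\rho r_l$ of $x$. By Lemma \ref{pou}(i), $\sigma$ lies in that hyperplane and in all these bricks. Hence $W\subset V_\sigma$. By \eqref{wm} and \eqref{convex} it follows that $\Pi_Ww_l=0$ and $\Pi_W\nu_l=0$ on $U$. This proves (c).

\medskip\noindent\emph{Step 5. Proof of (a).}
Take a periodic smooth partition of unity whose members $\vartheta$ are supported in unit balls $B(x_0,1)$, with bounded overlap. Then $\cS_v(w^0,0)$ is the sum over $\vartheta$ of
\[
\sym\big(\nabla(\vartheta w^0)^T\nabla w^0\big)+2\cB_v(\vartheta w^0).
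\]
It suffices to write each summand as $\sym\nabla u+F$, with $u,F$ supported in $B(x_0,2)$, $u$ bounded and $\|F\|_{2\theta}\lesssim\eps^2$. For the first term this is Lemma \ref{para}, together with the identity $\nabla a\odot p=\sym\nabla(ap)$ for constant $p$.

On $B(x_0,2)$ write $v=s+\sum_\iota A_\iota(x_0)G_\iota$, where $[\nabla s]_\theta\le\eps$. Affine maps do not contribute to $\cB$. So we may assume that $\nabla s$ and the $\nabla G_\iota$ vanish at $x_0$, and by Definition \ref{creased}(i) at most $N$ creases remain. Lemma \ref{para} applies to $\cB_s(\vartheta w^0)$.

We are left with the terms $\cB_{G_\iota}(a)$, where $a=\vartheta A_\iota(x_0)\cdot w^0$. Insert the last sum of \eqref{wm}, for all levels, and split $a=a'+a''$. Here $a'$ collects the faces $\tau$ which lie in a hyperplane owned by $\iota$. For such a face $A_{\iota,\omega(\tau)}\in V_\tau$. We may therefore replace $A_\iota(x_0)$ by $A_\iota(x_0)-A_{\iota,\omega(\tau)}$, whose norm is at most $C\eps$ by Definition \ref{creased}(ii). Hence $\|a'\|_{1+\theta}\lesssim\eps^2$, and Lemma \ref{para} applies to $\cB_{G_\iota}(a')$. By Lemma \ref{pou}(i), $a''$ vanishes near $\{\xi_{j_\iota}\cdot x\in Z_\iota\}$. So $\cB_{G_\iota}(a'')=0$ by \eqref{free}.
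\end{proof}

\subsection{One stage}\label{sstage}

Let $0<\eta<\frac15$ and put
\[
\eps=K^{-\eta},\qquad\kappa=K^{-2\theta+4\eta}\le\eps .
\]
We call a pair $(v,D)$ \emph{admissible} if $v$ is $\eps$-creased, $\frac14\le\lambda_j(D)\le4$ for all $j$, and $\|\nabla D\|_{2\theta-1}\le\eps$.

\begin{proposition}\label{stage}
There are $L$, $M$ and $C_0$, depending only on $n,k,\theta,\eta$, with the following property. For every admissible $(v,D)$ there are $w,u$ and $D'$ such that
\[
\cS_v(w,u)=D-D',\qquad\|w\|_{1+\theta}+\|u\|_0\le C_0,
\]
and the rescaled pair $\big(\kappa^{-1/2}K(v+w)(\cdot/K),\ \kappa^{-1}D'(\cdot/K)\big)$ is admissible.
\end{proposition}
\begin{proof}
We choose $L$, and then $M$, so large that all the factors $C_LC^M$ below are at most $K^{\eta/2}$, and that $\eps$ is small compared with $\eps_1$.

Take $w^0$, $\nu_m$ and $F$ from Proposition \ref{flat}. Then $\|F\|_{2\theta}\le\eps$, so Lemma \ref{amp} applies to $D-F-\kappa D_*$. It gives functions $f_m$ and an error $E$. Fix a smooth map $\Theta:\R^k\to\R^k$ such that $\Theta(\nu)$ is a multiple of $\nu$, with $\Theta(\nu)=\nu/|\nu|$ for $|\nu|\ge c_0/2$. Put
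\[
Y_m=\sqrt{f_m}\,\Theta(\nu_m),\qquad w^1=\sum_{m=1}^M\Gamma_mY_m,\qquad w=w^0+w^1 .
\]
Lemma \ref{amp} gives $\|\nabla^i\sqrt{f_m}\|_0\lesssim r_m^{\theta-i}$. With Proposition \ref{flat}(b) we obtain
\begin{equation}\label{Y}
\|Y_m\|_0\lesssim1,\qquad\|\nabla^iY_m\|_0\lesssim r_m^{\theta-1}r_M^{1-i}\le r_M^{\theta-i}\quad(i=1,2,3).
\end{equation}

By Proposition \ref{flat}(c) and \eqref{free}, all interactions vanish:
\[
\cB_{v+w^0}(w^1)=0,\qquad\nabla(\Gamma_mY_m)^T\nabla(\Gamma_lY_l)=0\quad(l\ne m).
\]
Hence \eqref{comp}, \eqref{wave} and Lemma \ref{amp} give
\[
\cS_v(w,0)\simeq D-\kappa D_*+E',\qquad
E'=E+\sum_m\Gamma_m^2\big(\nabla Y_m^T\nabla Y_m-\tfrac12\nabla^2f_m\big).
\]
This defines $u$, with $D'=\kappa D_*-E'$, and the bound by $C_0$ is clear.

After the substitution $x\mapsto x/K$, the function $\Gamma_m^2$ has $C^{1,\theta}$ norm $\lesssim K^{-2}$ and the bracket has $C^2$ norm $\lesssim K^{2-2\theta}$. As $1+\theta>2\theta$, we get $\kappa^{-1}\|E'(\cdot/K)\|_{2\theta}\lesssim K^{-4\eta}$. So $\kappa^{-1}D'(\cdot/K)$ has the required properties.

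It remains to describe the creases of $v+w$. We keep the old ones, and for each $m\le M$ we add the crease with index $j(m)$ and
\[
Z=\supp\Gamma_m\cap\bigcap_{l>M}J_{j(m),l},\qquad\gamma=\Gamma_m/[\Gamma_m']_\theta,\qquad A=[\Gamma_m']_\theta\,Y_m .
\]
By \eqref{sep}, sets $Z$ with the same index are at distance at least $2\rho r_M\ge6/K$. On a ball $B(x_0,2/K)$, Lemma \ref{profile}(ii) and \eqref{Y} give for the new creases
\[
|A|\lesssim K^\theta,\qquad|A-A(x_0)|\lesssim1,\qquad\big[\nabla\big((Y_m-Y_m(x_0))\Gamma_m\big)\big]_\theta\lesssim1 .
\]
Also $[\nabla w^0]_\theta\lesssim1$. Thus, on balls of radius $2/K$, the quantities in Definition \ref{creased}(ii),(iii) are $\lesssim1$ for $v+w$.

Under the rescaling we replace each $Z$ by $KZ$, which lies in the corresponding $\cC_j$. We replace $\gamma$ by $K^{1+\theta}\gamma(\cdot/K)$ and $A$ by $K^{-2\eta}A(\cdot/K)$. The quantities in (ii) and (iii) are multiplied by $\kappa^{-1/2}K^{-\theta}=K^{-2\eta}$, so they become smaller than $\eps$. The remaining conditions of the definition hold as well.
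\end{proof}

\subsection{Exact solutions}

\begin{theorem}\label{model}
Let $k\ge n$, $0<\alpha<1$ and $\Lambda,\delta>0$. There is $C_1$ with the following property. Let $v\in C^2(\R^n;\R^k)$ and let $D$ be a symmetric matrix field, with
\[
\|\nabla^2v\|_0\le\Lambda,\qquad\|D\|_2\le\Lambda,\qquad\tfrac14\le\lambda_j(D)\le4\quad\text{for all }j .
\]
Then there are $w\in C^{1,\alpha}$ and $u\in C^0$, with $\|w\|_{1+\alpha}\le C_1$ and $\|w\|_0+\|u\|_0\le\delta$, such that
\[
\nabla w^T\nabla w-2w\cdot\nabla^2v+2\sym\nabla u=D .
\]
\end{theorem}
\begin{proof}
Choose $\theta$ and $\eta$ with $\theta-2\eta>\alpha$, and put $s_q=s_0K^{-q}$. For small $s_0$ the pair $(s_0^{-1}v(s_0\cdot),D(s_0\cdot))$ is admissible, with no creases. We apply Proposition \ref{stage} repeatedly and return to the original variables. This gives $v_{q+1}=v_q+w_q$ and $D_q$, with $v_0=v$ and $D_0=D$, such that
\[
\cS_{v_q}(w_q,u_q)=D_q-D_{q+1},\qquad\|D_q\|_0\le C\kappa^q,
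\]
\[
\|w_q(s_q\cdot)\|_{1+\theta}\le C_0s_q\kappa^{q/2},\qquad\|u_q\|_0\le C_0s_q\kappa^q .
\]
Then $\|w_q\|_{1+\alpha}\le CC_0\kappa^{q/2}s_q^{-\alpha}$. This is summable because $\kappa^{1/2}=K^{-\theta+2\eta}$. Put
\[
w=\sum_qw_q,\qquad u=\sum_q\big(u_q-\nabla(v_q-v)^Tw_q\big).
\]
The maps $\nabla(v_q-v)$ are bounded independently of $q$ and $s_0$, so $\|w\|_0+\|u\|_0\le\delta$ for small $s_0$. By \eqref{comp}, $\cS_v(w,u)=D$.
\end{proof}

\begin{corollary}\label{vk}
Let $\Omega\subset\R^n$ be bounded and open, $k\ge n$ and $0<\alpha<1$. Let $A$ be a symmetric matrix field of class $C^2$ on $\R^n$. The maps $v\in C^{1,\alpha}(\bar\Omega;\R^k)$ for which
\[
\sym\nabla u+\tfrac12\nabla v^T\nabla v=A\quad\text{in }\Omega
\]
holds with some $u\in C^{1,\alpha}(\bar\Omega;\R^n)$ are dense in $C^0(\bar\Omega;\R^k)$.
\end{corollary}
\begin{proof}
It suffices to approximate a map $v_0\in C_c^\infty$, and we may assume that $A$ has compact support. For large $t$, Theorem \ref{model} applies to $v_0/t$ and $D=D_*+t^{-2}(2A-\nabla v_0^T\nabla v_0)$. It gives $w$ and $\tilde u$, with $\|w\|_0$ as small as we wish. Then
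\[
v=v_0+tw,\qquad u=t^2\tilde u-t\nabla v_0^Tw-\tfrac12t^2D_*x
\]
solve the equation on $\R^n$. Since $\sym\nabla u\in C^\alpha$ and $\Delta u=2\operatorname{div}\sym\nabla u-\nabla\operatorname{tr}\sym\nabla u$, interior Schauder estimates give $u\in C^{1,\alpha}(\bar\Omega)$.
\end{proof}

For the nonlinear problem we need smooth approximate solutions.

\begin{corollary}\label{smooth}
In Theorem \ref{model} assume also $\|\nabla^2v\|_2\le\Lambda$. There is $C_2=C_2(n,k,\alpha,\Lambda)$ such that for each $t\in(0,1)$ there are smooth $w,u$ with
\[
\|w\|_0\le1,\quad\|\nabla w\|_0\le C_2,\quad\|\nabla^2w\|_0\le C_2t^{\alpha-1},\quad\|u\|_2\le C_2t^{-2},\quad\|\cS_v(w,u)-D\|_0\le C_2t^{2\alpha}.
\]
\end{corollary}
\begin{proof}
Take $\delta=1$, and mollify the solution and its equation at scale $t$. Apply \eqref{comm} to $\nabla w^T\nabla w$ with $a=\alpha$, and to $w\cdot\nabla^2v$ with $a=1$. Mollification changes $D$ and $\nabla^2v$ by $O(t^2)$.
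\end{proof}

\section{Isometric embeddings}

We start from the Nash--Kuiper theorem \cite{N,K}: a smooth strictly short immersion of a closed smooth Riemannian $n$-manifold into $\R^m$, $m>n$, is a uniform limit of $C^1$ isometric immersions, which can be taken to be embeddings if the given map is one. The following is our main result.

\begin{theorem}\label{main}
Let $\cM$ be a closed smooth manifold of dimension $n$, with a Riemannian metric $g$ of class $C^\beta$, $0<\beta\le2$. Let $k\ge n$ and $0<\alpha<\beta/2$. Then every short $C^1$ immersion $\cM\to\R^{n+k}$ is a uniform limit of isometric immersions of class $C^{1,\alpha}$. If it is an embedding, they can be taken to be embeddings.

In particular, if $g$ is of class $C^2$, then for every $\alpha<1$ there is an isometric embedding $(\cM,g)\to\R^{2n}$ of class $C^{1,\alpha}$.
\end{theorem}
\begin{proof}
The last statement follows from the others by scaling down a Whitney embedding \cite{W}.

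\medskip\noindent\emph{Step 1. Covers.}
Regard $\cM$ as a smooth submanifold of some $\R^s$. We measure tensors with the induced smooth metric $\hat g$. Choose exponents and an integer $P>s$ with
\[
\alpha<(1-s/P)\,\alpha_1,\qquad\alpha_1<\beta/2,\qquad\alpha_1<\alpha_2<1 .
\]
Consider $P$ grids of cubes of side $h$ in $\R^s$, shifted from each other by multiples of $\frac hP(1,\dots,1)$. Each point is at distance at least $h/(2P)$ from the walls of all but at most $s$ of the grids. For small $h$, the part of $\cM$ in each closed cube lies in a coordinate ball in which $0.9\le\lambda_j(\hat g)\le1.1$ for all $j$.

For each grid fix smooth functions $\chi_1,\chi_2,\chi_3:\cM\to[0,1]$ as follows. We take $\chi_1=1$ at distance at least $h/(4P)$ from the walls, $\chi_2=1$ near $\supp\chi_1$, $\chi_3=1$ near $\supp\chi_2$, and $\chi_3=0$ near the walls. At stage $q=0,1,\dots$ we use the grid with number $q\bmod P$.

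\medskip\noindent\emph{Step 2. Parameters and inductive assumptions.}
We choose small positive constants $\sigma,\delta,c,t,d_0$ in this order, then a map $y_0$, and finally a small $\ell_0>0$. Put
\[
\mu=t^{2\alpha_1},\qquad\ell_q=\ell_0t^q,\qquad\psi=\tfrac12+(\tfrac12-\mu)\chi_1,\qquad d_{q+1}=(1-\chi_2^2\psi)\,d_q .
\]
The $d_q$ are smooth functions on $\cM$. We have $\mu d_q\le d_{q+1}\le d_q$, with $d_{q+1}=\mu d_q$ where $\chi_1=1$, and $d_{q+1}\ge d_q/2$ where $\chi_2<1$. Therefore
\begin{equation}\label{dq}
d_0\mu^q\le d_q\le d_0\mu^{(P-s)\lfloor q/P\rfloor}.
\end{equation}
Each derivative of $\log d_q$ grows at most linearly in $q$.

Below, $C$ is independent of the small parameters and of $q$. We write $o(1)$ for a quantity which can be made arbitrarily small, uniformly in $q$ and on $\cM$, by the choice of $d_0$ and then of $\ell_0$. Since $t<\sqrt\mu$ and $t^\beta<\mu$, the following are $o(1)$:
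\begin{equation}\label{small}
\sqrt{d_q},\qquad C(y_0)(1+q)^4\ell_q/\sqrt{d_q},\qquad\ell_q^\beta/d_q .
\end{equation}
Here $C(y_0)$ is any constant fixed before $\ell_0$.

We construct smooth maps $y_q$ such that, with $E_q=g-y_q^*e-d_q\hat g$,
\begin{equation}\label{ind}
|E_q|\le\sigma d_q,\qquad|\nabla^2y_q|\le c\sqrt{d_q}/\ell_q,
\end{equation}
\begin{equation}\label{incr}
|y_{q+1}-y_q|\le C\ell_q\sqrt{d_q},\qquad|\nabla(y_{q+1}-y_q)|\le C\sqrt{d_q}.
\end{equation}
By \eqref{dq} and \eqref{incr} we will have $\|y_q-y_0\|_1=o(1)$.

To find $y_0$, shrink the given map slightly and smooth it. For small $d_0$ it is strictly short for $g-d_0\hat g$. Apply the Nash--Kuiper theorem to a smooth metric close to $g-d_0\hat g$, and smooth the result. This gives a smooth immersion, respectively embedding, $y_0$ which is close to the given map and has $|E_0|\le\delta d_0$. The second inequality in \eqref{ind} holds for $q=0$ when $\ell_0$ is small.

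We now pass from $y=y_q$ to $y_{q+1}$, writing $d,\ell,E$ for $d_q,\ell_q,E_q$. We work in the chart of one cube. The changes made in different cubes have disjoint supports. The function $d$ varies by a factor $1+o(1)$ on balls of radius $C\ell$, and Christoffel symbols contribute only $o(\sqrt d/\ell)$ to $\nabla^2y$.

\medskip\noindent\emph{Step 3. Mollification.}
Let a bar denote mollification at scale $\ell$ in the chart. Put $\tilde y=y+\chi_3(\bar y-y)$ and $\tilde E=g-\tilde y^*e-d\hat g$. By \eqref{ind},
\[
\ell^{i-1}|\nabla^i(\bar y-y)|\le Cc\sqrt d\quad(i=0,1),\qquad
\ell^{i-1}|\nabla^i\bar y|\le Cc\sqrt d\quad(i=2,3,4).
\]
We have $\nabla\tilde y=(1-\chi_3)\nabla y+\chi_3\nabla\bar y+o(d)$ and $\bar g-g=O(\ell^\beta)=o(d)$. With \eqref{comm} this gives
\begin{equation}\label{Et}
\tilde E=(1-\chi_3)E+\chi_3\bar E+O(c^2d)+o(d).
\end{equation}
The smooth field $F=\bar g-\bar y^*e-d\hat g$ equals $\tilde E+o(d)$ near $\supp\chi_2$. Again by \eqref{comm}, it satisfies $\ell^i|\nabla^iF|\le C(\sigma+c^2)d$ for $i\le2$.

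\medskip\noindent\emph{Step 4. Wrinkling.}
Let $\mathcal N_0$ be an $(n+k)\times k$ matrix field whose columns form a smooth orthonormal normal frame of $y_0$ on the coordinate ball. Projection and orthonormalization give a normal frame $\mathcal N=\mathcal N_0+o(1)$ of $\bar y$. Put $T=\nabla\bar y(\nabla\bar y^T\nabla\bar y)^{-1}$. Then
\[
\nabla\bar y^T\mathcal N=0,\qquad\nabla\bar y^TT=I,\qquad\ell^i\big(|\nabla^i\mathcal N|+|\nabla^iT|\big)\le C\sqrt d\quad(i=1,2).
\]
We regard
\[
D=\chi_3(\psi\hat g+F/d)+(1-\chi_3)D_*,\qquad v=\frac{\chi_3}{\ell\sqrt d}\,\mathcal N_0^T(\bar y-y_0)
\]
as functions of $X=x/\ell\in\R^n$, extended by $D_*$ and $0$ outside the cube. Derivatives of $D,v,w,u$ are taken with respect to $X$. For small $\sigma$ and $c$ we have $\frac14\le\lambda_j(D)\le4$ and $\|D\|_2\le C$. By Step 3 and \eqref{small},
\[
\|\nabla^2v\|_2\le Cc,\qquad\nabla^2v=\frac\ell{\sqrt d}\,\mathcal N^T\nabla^2\bar y+o(1)\quad\text{on }\supp\chi_2 .
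\]
Take $w,u$ from Corollary \ref{smooth}, with exponent $\alpha_2$ and parameter $t$. Set
\[
y_{q+1}=\tilde y+z,\qquad z=\ell\chi_2\sqrt d\,\mathcal Nw(x/\ell)+\ell\chi_2^2d\,Tu(x/\ell).
\]
On $\supp z$ we have $\tilde y=\bar y$. Differentiating $\nabla\bar y^T\mathcal N=0$, we find
\[
\nabla\bar y^T\nabla z=-\chi_2d\,w\cdot\nabla^2v+\chi_2^2d\,\nabla u+o(d),\qquad
\nabla z^T\nabla z=\chi_2^2d\,\nabla w^T\nabla w+o(d).
\]
Hence $y_{q+1}^*e-\tilde y^*e=\chi_2^2d\,\cS_v(w,u)-2(\chi_2-\chi_2^2)d\,w\cdot\nabla^2v+o(d)$. By the definitions of $D$ and $d_{q+1}$,
\begin{equation}\label{Enew}
E_{q+1}=(1-\chi_2^2)\tilde E+2(\chi_2-\chi_2^2)d\,w\cdot\nabla^2v+O(t^{2\alpha_2}d)+o(d).
\end{equation}

\medskip\noindent\emph{Step 5. Closing the induction.}
The bounds \eqref{incr} follow from Steps 3 and 4. Since $\alpha_1<\alpha_2<1$, for small $t$ we also have
\[
|\nabla^2y_{q+1}|\le Ct^{\alpha_2-1}\frac{\sqrt d}\ell\le c\,t^{\alpha_1-1}\frac{\sqrt d}\ell\le c\,\frac{\sqrt{d_{q+1}}}{\ell_{q+1}} .
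\]
Put $e_q=|E_q|/d_q$. For small $c$ and $t$, \eqref{Et} and \eqref{Enew} give
\begin{equation}\label{rec}
e_{q+1}(x)\le\delta\ \text{ if }\chi_2(x)=1,\qquad
e_{q+1}(x)\le\delta+C\sup_{B(x,C\ell_q)}e_q\ \text{ for all }x .
\end{equation}
Fix $x$. Among any $s+1$ consecutive stages there is one at which $\chi_2=1$ within distance $h/(4P)$ of $x$. We take $\ell_0$ so small that $\sum_qC\ell_q<h/(4P)$. Then we can iterate \eqref{rec} backwards, at most $s+1$ times, until we reach such a stage or the initial bound $e_0\le\delta$. This gives $e_{q+1}\le\delta(1+C+\dots+C^{s+1})\le\sigma$, by the choice of $\delta$. Thus \eqref{ind} holds for $q+1$.

\medskip\noindent\emph{Step 6. The limit.}
Interpolation between \eqref{ind} and \eqref{incr}, together with \eqref{dq}, gives
\[
\|y_{q+1}-y_q\|_{1+\alpha}\le C\,\ell_{q+1}^{-\alpha}\sup\sqrt{d_q}\le C'\,t^{q((1-s/P)\alpha_1-\alpha)},
\]
with $C'$ independent of $q$. So $y_q$ converges in $C^{1,\alpha}$ to a map $y$. Since $d_q\to0$, we have $y^*e=g$. By \eqref{incr}, $\|y-y_0\|_0$ tends to zero with $\ell_0$.

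Finally, suppose that $y_0$ is an embedding. The metric $y_0^*e$ is close to $g$, and $\|\nabla y-\nabla y_0\|_0$ is small by the choice of $d_0$. Hence $y$ is injective on all balls of some radius which depends on $y_0$ but not on $\ell_0$. Pairs of points which lie in no such ball have $y_0$-images at distance bounded below. They stay apart when $\ell_0$ is small, so $y$ is an embedding.
\end{proof}

\begin{remark}\label{sharp}
In the last statement of Theorem \ref{main}, neither the dimension nor the exponent can be improved in general.

If $n$ is a power of $2$, the real projective space of dimension $n$ does not embed in $\R^{2n-1}$ (see \cite{MS}).

For $n\ge8$ the statement is false with $\alpha=1$, even for smooth metrics. A $C^{1,1}$ isometric immersion satisfies the Gauss equations almost everywhere, because the identity which expresses $\partial_{ac}y\cdot\partial_{bd}y-\partial_{ad}y\cdot\partial_{bc}y$ through second derivatives of $y^*e$ passes to $W^{2,2}$ limits. In codimension $n$ the second fundamental form has $n^2(n+1)/2$ components. The space of curvature tensors has the larger dimension $n^2(n^2-1)/12$. So the curvature must lie in a proper algebraic subset, and a suitable metric avoids this subset on an open set.

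For every $n$, a flat $n$-torus has no smooth isometric immersion into $\R^{2n-1}$ \cite{T}. We do not prove a H\"older version of this obstruction, and Theorem \ref{main} says nothing about codimension less than $n$.
\end{remark}

\begin{remark}
The statement about immersions also holds for compact manifolds with smooth boundary. Since $n+k\ge2n$, a smooth strictly short immersion extends by general position to an immersion of the double. The metric extends to one for which this immersion is short, and Theorem \ref{main} applies.
\end{remark}

\end{document}
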